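\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,ytableau}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\row}{row}
\ytableausetup{boxsize=1.15em,centertableaux}

\title[A quantum Littlewood-Richardson rule]{A quantum Littlewood-Richardson rule by self-switching tableaux}
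\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a Littlewood-Richardson rule in terms of Young tableaux for the quantum cohomology of Grassmannians. Every 3-point Gromov-Witten invariant counts Littlewood-Richardson tableaux which are fixed by tableau switching and obey one flag condition. As consequences we obtain
(1) a threshold level statistic which computes the fusion rules of $\widehat{\mathfrak{sl}}_m$ in every rank and at all levels at once;
(2) a tableau formula for the corresponding $k$-Catalan-Kostka coefficients at $t=1$, with no hypothesis that the indices concatenate to a partition;
(3) membership of fusion multiplicities in $\#\mathrm{P}$ when the level and weights are written in binary.
The proof expresses each invariant, up to sign, as the trace of an involution which permutes part of a canonical basis for $GL_{2r}$, where $r$ is the rank of the tautological bundle.
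\end{abstract}

\maketitle

\section{Introduction}

Let $\Psi$ be a root ideal, that is, an upper order ideal in the poset of positive roots $\{(i,j) \mid i<j\}$. The Catalan function of $\Psi$ and a weight $\gamma$ is
\[
H(\Psi;\gamma)=\prod_{(i,j)\in\Psi}(1-tR_{ij})^{-1}s_\gamma ,
\]
where the $R_{ij}$ are raising operators. Taking $\Psi=\{(i,j)\mid j-i>k-\lambda_i\}$ and $\gamma=\lambda$ gives the $k$-Schur function $\fs^{(k)}_\lambda$ \cite{BMPS1}. At $t=1$ a product of two $k$-Schur functions is again a Catalan function, and its $k$-Schur coefficients are Gromov-Witten invariants of the complete flag variety. Counting these invariants with tableaux is a central problem of the subject.

Blasiak, Morse, Pun, and Summers \cite{BMPS2} solved this problem for a Schur function times a $k$-Schur function whose indices concatenate to a partition. That hypothesis excludes most of the oldest case of the problem, the quantum cohomology of Grassmannians. We settle this case.

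\subsection{The rule}

Fix positive integers $r,m$ and set $n=r+m$. Let $\Par^m_r$ be the set of partitions with at most $r$ parts, each at most $m$. We write $\ell(\lambda)$ for the number of nonzero parts of $\lambda$ and pad with zeros when convenient. The small quantum cohomology ring $QH=QH^*(\Gr(r,\CC^n))$ has the $\ZZ$-basis $\{q^d\sigma_\gamma \mid d\ge0,\ \gamma\in\Par^m_r\}$. Its structure constants, defined by
\[
\sigma_\lambda\,\sigma_\mu=\sum_{\gamma,d}C_{\lambda\mu}^{\gamma,d}\,q^d\sigma_\gamma ,
\]
are the 3-point Gromov-Witten invariants of genus 0. They count rational curves and so are nonnegative.

It is convenient to record the pair $(\gamma,d)$ by one partition. Set
\[
\Pi=\{(m^p,\eta)\mid p\ge0,\ \eta\in\Par^{m-1}_r\}.
\]
For $\nu=(m^p,\eta)\in\Pi$, let $\nu^+=(m^{p+1},\eta_1+1,\dots,\eta_r+1)$; this adds to $\nu$ a rim hook of size $n$ which meets all $m$ columns. The map $\nu\mapsto\nu^+$ is a bijection from $\Pi$ to $\Pi\setminus\Par^m_r$. So each $\nu\in\Pi$ is obtained by adding $d$ such hooks to some $\gamma\in\Par^m_r$, for a unique pair $(\gamma,d)$, and we write
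\[
N_{\lambda\mu}^\nu:=C_{\lambda\mu}^{\gamma,d}.
\]

\begin{definition}
For $\lambda,\mu\in\Par^m_r$, let $\kappa=\kappa(\lambda,\mu)$ be the partition with at most $2r$ parts such that
\begin{equation}\label{e kappa}
\{\kappa_i+2r-i\}_{i=1}^{2r}=\{2(\lambda_i+r-i)+1\}_{i=1}^r\ \sqcup\ \{2(\mu_i+r-i)\}_{i=1}^r .
\end{equation}
\end{definition}

Thus $\kappa$ has empty 2-core and 2-quotient $(\lambda,\mu)$. Its size is $2|\lambda|+2|\mu|$, and it does not change when $r$ is increased.

Tableau switching \cite{BSS} is the jeu de taquin bijection which proves the symmetry of Littlewood-Richardson coefficients in their two lower indices. When the two indices are equal it is an involution on one set of tableaux, and we call its fixed points \emph{self-switching} (see Section~\ref{s switching}).

\begin{theorem}\label{t main}
Let $\lambda,\mu\in\Par^m_r$, let $\nu\in\Pi$, and let $p$ be the number of parts of $\nu$ equal to $m$. Then $N_{\lambda\mu}^\nu$ is the number of Littlewood-Richardson tableaux $T$ of shape $\kappa(\lambda,\mu)/\nu$ and content $\nu$ such that
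\begin{enumerate}
\item[(i)] $T$ is self-switching, and
\item[(ii)] all entries $\le p$ of $T$ lie in the first $p+r$ rows.
\end{enumerate}
\end{theorem}

Without condition (ii) the count is the Littlewood-Richardson coefficient $c_{\lambda\mu}^\nu$. The whole quantum correction is therefore carried by one flag condition. The theorem bears on three lines of work.

\textbf{Gromov-Witten invariants.}
The rim hook rule \cite{BCF} computes $N_{\lambda\mu}^\nu$ with signs, and Postnikov \cite{Pos} showed that these numbers are the Schur coefficients of toric Schur polynomials. Tableau rules were found in special cases \cite{Tud,SS,MS,BMPS2}. A positive rule in general is known, but it is not a tableau rule: one converts the invariant to an intersection number on a two-step flag variety \cite{BKT} and then counts puzzles \cite{BKPT}. Gorbounov, Korff, and Mihalcea \cite{GKM} recently described this as the only positive formula available and noted that a Littlewood-Richardson rule was still missing. Theorem~\ref{t main} supplies one. Its proof uses neither puzzles nor two-step flag varieties.

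\textbf{Fusion rules and threshold levels.}
The $N_{\lambda\mu}^\nu$ are also the fusion multiplicities of $\widehat{\mathfrak{sl}}_m$ at level $r$, and of $\widehat{\mathfrak{sl}}_r$ at level $m$ (see \cite{GW,BCF,KS}). They increase with the level until they reach the tensor product multiplicity. A problem going back to \cite{CMW} asks for one set of objects counting the tensor product multiplicity, with an explicit \emph{threshold level} at which each object enters the fusion product. Solutions are known for $\mathfrak{sl}_3$ and $\mathfrak{sl}_4$ \cite{BMW,BKMW}. In Theorem~\ref{t main} the level $r$ appears only in condition (ii), so we obtain a solution in every rank (Corollary~\ref{c threshold}).

\textbf{Complexity.}
The puzzles of \cite{BKPT} have side length $r+m$. Our tableaux have at most $2r$ rows, however large $m$ is. It follows that the fusion multiplicities lie in $\#\mathrm{P}$ for binary input (Corollary~\ref{c complexity}), as the Littlewood-Richardson coefficients do.

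\subsection{The method}

We first write $N_{\lambda\mu}^\nu$ as a coefficient of a symmetric polynomial $D$ in $2r$ variables, defined by lowering operators over a rectangular root ideal (Section~\ref{s lowering}). We then \emph{double} the root ideal. This gives a complete intersection $Z$ in the space of pairs of flags in $\CC^{2r}$, and the involution exchanging the two flags has trace $D(x_1^2,\dots,x_{2r}^2)$ on the dual of a space of sections over $Z$ (Section~\ref{s flags}). Finally, $Z$ is a Schubert variety, so the relevant multiplicity space has a basis drawn from the dual canonical basis. The involution permutes this basis up to one overall sign, and its trace counts fixed points (Section~\ref{s canonical}).

The count of $c_{\lambda\mu}^\nu$ by condition (i) alone is a form of the domino rule of Carr\'e and Leclerc \cite{CL}; see van Leeuwen \cite{vL}. The idea of counting fixed tableaux by a trace on a canonical basis is due to Berenstein-Zelevinsky \cite{BZ} and Stembridge \cite{Ste}. Sections over Schubert varieties of pairs of flags were studied by Kumar \cite{Kum}, and their crystals in \cite{KRV}. The new point is that the quantum relation becomes a Schubert condition after doubling.

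Our result covers the $k$-Schur coefficients which come from Grassmannians. It does not give a rule for arbitrary Gromov-Witten invariants of the complete flag variety.

\section{Self-switching tableaux}\label{s switching}

Diagrams are drawn in English notation. A \emph{Littlewood-Richardson (LR) tableau} is a semistandard skew tableau whose rows, read from right to left and from top to bottom, form a lattice word.

\begin{definition}
Let $T$ be an LR tableau of shape $\kappa/\nu$ and content $\nu$. Rectify $T$ by jeu de taquin, sliding into the boxes of $\nu$ one row at a time, from the last row to the first, and from right to left within each row. When a slide begins in row $i$, record $i$ in the outer box which that slide vacates. Let $T^\dagger$ be the tableau of recorded entries. We call $T$ \emph{self-switching} if $T^\dagger=T$.
\end{definition}

By \cite{BSS}, $T^\dagger$ is again an LR tableau of shape $\kappa/\nu$ and content $\nu$, and $T^{\dagger\dagger}=T$.

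\begin{example}\label{ex main}
Let $r=2$, $m=3$, and $\nu=321$. Then $\nu=(1)^+$ and $p=1$, so $N_{\lambda\mu}^\nu$ is the coefficient of $q\sigma_1$. Condition (ii) says that the fourth row contains no 1.

For $\lambda=2$ and $\mu=22$ we have $\kappa=4431$, and there are three LR tableaux:
\[
\begin{ytableau}{}&{}&{}&1\\{}&{}&1&2\\{}&1&2\\3\end{ytableau}\qquad
\begin{ytableau}{}&{}&{}&1\\{}&{}&1&2\\{}&1&3\\2\end{ytableau}\qquad
\begin{ytableau}{}&{}&{}&1\\{}&{}&1&2\\{}&2&3\\1\end{ytableau}
\]
Switching exchanges the first and third and fixes the second, which satisfies (ii). This agrees with $\sigma_2\,\sigma_{22}=q\sigma_1$.

For $\lambda=\mu=21$ we have $\kappa=4422$, and there are two LR tableaux:
\[
\begin{ytableau}{}&{}&{}&1\\{}&{}&1&2\\{}&1\\2&3\end{ytableau}\qquad
\begin{ytableau}{}&{}&{}&1\\{}&{}&1&2\\{}&2\\1&3\end{ytableau}
\]
Both are self-switching, in accordance with $c_{21,21}^{321}=2$. Only the first satisfies (ii), and indeed $\sigma_{21}^2=\sigma_{33}+q\sigma_1$.
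\end{example}

\section{Fusion rules and $k$-Schur functions}

We record the consequences of Theorem~\ref{t main} before turning to its proof.

\subsection{Threshold levels}

Index the dominant weights of $\mathfrak{sl}_m$ by partitions $\lambda$ with all parts less than $m$, the highest weight being the conjugate $\lambda'$. This weight is integrable at level $r$ when $\ell(\lambda)\le r$. Let $\lambda,\mu,\eta$ be three such partitions with $|\lambda|+|\mu|-|\eta|=pm$ for an integer $p\ge0$; otherwise all multiplicities vanish. Put $\nu=(m^p,\eta)$. When the three weights are integrable at level $r$, the multiplicity of $\eta'$ in the level $r$ fusion product of $\lambda'$ and $\mu'$ is $N_{\lambda\mu}^\nu$ \cite{GW,BCF,KS}. We take it to be zero when they are not.

Let $\mathcal T$ be the set of self-switching LR tableaux of shape $\kappa(\lambda,\mu)/\nu$ and content $\nu$. For $T\in\mathcal T$, let $\row_p(T)$ be the largest index of a row containing an entry $\le p$, with $\row_0(T)=0$. Define
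\[
\lev(T)=\max\big\{\ell(\lambda),\ \ell(\mu),\ \ell(\eta),\ \row_p(T)-p\big\}.
\]

\begin{corollary}\label{c threshold}
For every $r\ge1$, the multiplicity of $\eta'$ in the level $r$ fusion product of $\lambda'$ and $\mu'$ is $|\{T\in\mathcal T\mid \lev(T)\le r\}|$. The tensor product multiplicity is $|\mathcal T|$.
\end{corollary}

\begin{proof}
Neither $\kappa(\lambda,\mu)$ nor $\nu$ depends on $r$, so neither does $\mathcal T$. The first statement is now Theorem~\ref{t main}. The second follows by taking $r$ large.
\end{proof}

The last two tableaux of Example~\ref{ex main} have levels 2 and 3. These are the known threshold levels of the two copies of the adjoint representation of $\mathfrak{sl}_3$ in its own tensor square.

\subsection{$k$-Catalan-Kostka coefficients}

Let $k=n-1$. For $\lambda\in\Par^m_r$ the root ideal defining $\fs^{(k)}_\lambda$ is empty, so $\fs^{(k)}_\lambda=s_\lambda$. As in \cite{BMPS2}, the product $s_\lambda s_\mu$ is the value at $t=1$ of $H(\Psi;\lambda\mu)$, where $\Psi=\{(i,j)\mid i\le r<j\le 2r\}$ and $\lambda\mu$ is the concatenation. The $k$-Schur coefficients of this Catalan function are denoted $K^{\Psi,k}_{\nu,\lambda\mu}(t)$ there.

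\begin{corollary}
For all $\lambda,\mu\in\Par^m_r$ and $\nu\in\Pi$, the coefficient $K^{\Psi,k}_{\nu,\lambda\mu}(1)$ is the number of tableaux in Theorem~\ref{t main}.
\end{corollary}

\begin{proof}
Lapointe and Morse \cite{LM} proved that the $k$-Schur structure constants whose three indices lie in $\Pi$ are the structure constants of $QH$.
\end{proof}

\subsection{Binary input}

\begin{corollary}\label{c complexity}
The function $N_{\lambda\mu}^\nu$ is $\#\mathrm{P}$-complete when $r$ is given in unary and $m$, $p$, and the parts of $\lambda,\mu,\eta$ are given in binary.
\end{corollary}

\begin{proof}
We may assume $\ell(\nu)\le 2r$. Encode $T$ by the number of $i$'s in row $j$, for $i,j\le 2r$. The LR conditions and (ii) are linear constraints on these numbers. Switching is a composite of $(2r)^2$ Bender-Knuth involutions \cite{BSS}, each given by additions, subtractions, minima, and maxima on a Gelfand-Tsetlin pattern with $4r$ rows. So (i) can also be checked in polynomial time, and the function is in $\#\mathrm{P}$. For large $m$ it includes all Littlewood-Richardson coefficients, which are $\#\mathrm{P}$-complete \cite{Nar}.
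\end{proof}

\section{A lowering operator formula}\label{s lowering}

Let $x=(x_1,\dots,x_{2r})$, and let $x'$ and $x''$ be its first and last $r$ variables. Write $\Delta$ for the Vandermonde determinant, $\rho=(2r-1,\dots,1,0)$, and $x^2=(x_1^2,\dots,x_{2r}^2)$. For $0\le p\le r$ and a partition $\nu$ with at most $2r$ parts, define the root ideal $\Psi_p=\{(i,j)\mid i\le p,\ p+r<j\le 2r\}$ and
\begin{equation}\label{e D}
D_p(\nu)(x)=\sum_{w\in S_{2r}}w\Bigg(x^\nu\,\frac{\prod_{(i,j)\in\Psi_p}(1-x_j/x_i)}{\prod_{i<j}(1-x_j/x_i)}\Bigg).
\end{equation}
Equivalently, $\Delta(x)D_p(\nu)$ is the antisymmetrization of $x^{\nu+\rho}\prod_{(i,j)\in\Psi_p}(1-x_j/x_i)$.

We use three standard facts about $QH$ \cite{Ber}. Set $\sigma_i=0$ unless $0\le i\le m$, and put
\[
H(z)=\sum_{i=0}^m\sigma_iz^i,\qquad E(z)=\sum_{i=0}^r(-1)^i\sigma_{1^i}z^i .
\]
The quantum Giambelli formula, the quantum relations, and a case of the quantum Pieri rule read
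\begin{align}
\sigma_\lambda&=\det(\sigma_{\lambda_i-i+j})_{1\le i,j\le r}&&\text{for }\lambda\in\Par^m_r,\label{e giambelli}\\
H(z)E(z)&=1+(-1)^rqz^n,\label{e whitney}\\
\sigma_{1^r}\,\sigma_\eta&=\sigma_{\eta+1^r}&&\text{for }\eta\in\Par^{m-1}_r.\label{e pieri}
\end{align}

For $\nu=(m^p,\eta)\in\Pi$, set $\sigma_\nu=\sigma_m^p\sigma_\eta$. By \eqref{e giambelli} this agrees with the Schubert class when $\nu\in\Par^m_r$, and $\sigma_{(m^p,\gamma)}=\sigma_m^p\sigma_\gamma$ for every $\gamma\in\Par^m_r$. The top coefficient of \eqref{e whitney} gives $\sigma_m\sigma_{1^r}=q$, so $\sigma_{\nu^+}=q\sigma_\nu$ by \eqref{e pieri}. Hence $\{\sigma_\nu\}_{\nu\in\Pi}$ is the basis $\{q^d\sigma_\gamma\}$, and
\[
\sigma_\lambda\sigma_\mu=\sum_{\nu\in\Pi}N_{\lambda\mu}^\nu\,\sigma_\nu .
\]
Multiplication by $\sigma_{1^r}$ maps this basis into itself by \eqref{e pieri}. It is injective because $\sigma_{1^r}$ divides $q$.

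\begin{proposition}\label{p lowering}
If $\nu=(m^p,\gamma)$ with $0\le p\le r$ and $\gamma\in\Par^m_r$, then
\[
\sum_{\lambda,\mu\in\Par^m_r}N_{\lambda\mu}^\nu\,s_\lambda(x')s_\mu(x'')=\pm D_p(\nu)(x).
\]
If $\nu\in\Pi$ has more than $2r$ parts, then $N_{\lambda\mu}^\nu=0$ for all $\lambda,\mu\in\Par^m_r$.
\end{proposition}

\begin{proof}
The Cauchy identity and \eqref{e giambelli} give
\begin{equation}\label{e cauchy}
\prod_{i=1}^rH(x_i)=\sum_{\gamma\in\Par^m_r}\sigma_\gamma\,s_\gamma(x').
\end{equation}
So $\sum N_{\lambda\mu}^\nu s_\lambda(x')s_\mu(x'')$ is the coefficient of $\sigma_\nu$ in $\prod_{i=1}^{2r}H(x_i)$.

Identify a wedge product $g_1\wedge\dots\wedge g_a$ of elements of $QH[z]$ with the alternant $\det(g_j(x_i))$. Consider the $2r$ polynomials
\begin{equation}\label{e list}
z^b\quad(r-p\le b<2r-p),\qquad z^aE(z)\quad(0\le a<r),
\end{equation}
all of degree less than $2r$. Work modulo the first group. The $z^aE(z)$ with $a<r-p$ are then unitriangular in $1,\dots,z^{r-p-1}$. The other $p$ are triangular in $z^{2r-p},\dots,z^{2r-1}$, with diagonal entries $(-1)^r\sigma_{1^r}$. The wedge product of \eqref{e list} is therefore $\pm\sigma_{1^r}^p\Delta(x)$. Multiplying each polynomial by $H(z)$ and using \eqref{e whitney} and \eqref{e cauchy}, we obtain
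\begin{equation}\label{e wedge}
\pm\,\sigma_{1^r}^p\,\Delta(x)\prod_{i=1}^{2r}H(x_i)
=\sum_{\gamma\in\Par^m_r}\sigma_\gamma\Big(\bigwedge_{i=1}^r z^{\gamma_i+2r-p-i}\Big)\wedge\bigwedge_{a=0}^{r-1}z^a\big(1+(-1)^rqz^n\big).
\end{equation}

Compare coefficients of $q^p\sigma_\gamma=\sigma_{1^r}^p\sigma_\nu$. On the left we get $\pm\Delta(x)$ times the coefficient of $\sigma_\nu$ in $\prod H(x_i)$. On the right, the last wedge product is $\pm\Delta(y)\prod_i(1+(-1)^rqy_i^n)$ in $r$ variables $y$. Its coefficient of $q^p$ is $\pm\Delta(y)\,e_p(y_1^n,\dots,y_r^n)$, which up to sign is the antisymmetrization of
\[
\prod_{i\le p}y_i^{\,n+p-i}\ \prod_{j>p}y_j^{\,r-j}\ \prod_{i\le p<j}(y_i-y_j).
\]
Take $y=(x_1,\dots,x_p,x_{p+r+1},\dots,x_{2r})$ and use $x_{p+1},\dots,x_{p+r}$ for the other wedge factor. Since $(n+p-i)+(r-p)=m+2r-i$, the coefficient on the right of \eqref{e wedge} is, up to sign, the antisymmetrization of $x^{\nu+\rho}\prod_{\Psi_p}(1-x_j/x_i)$. This proves the first statement.

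For the second, take $p=r$ in \eqref{e wedge}. If $\sigma_\nu$ occurs in $\prod H(x_i)$, then $\sigma_{1^r}^r\sigma_\nu=q^a\sigma_\gamma$ for some $a\le r$ and $\gamma\in\Par^m_r$. Multiplying by $\sigma_m^r$ gives $q^{r-a}\sigma_\nu=\sigma_{(m^r,\gamma)}$. So $\nu$ is contained in $(m^r,\gamma)$ and has at most $2r$ parts.
\end{proof}

The next lemma is Littlewood's description of plethysm with the second power sum.

\begin{lemma}\label{l littlewood}
Let $g$ be a symmetric polynomial in $x$ and let $\kappa=\kappa(\lambda,\mu)$. The coefficient of $s_\kappa(x)$ in $g(x^2)$ equals, up to sign, the coefficient of $s_\lambda(x')s_\mu(x'')$ in $g(x)$.
\end{lemma}

\begin{proof}
The first coefficient is that of $x^{\kappa+\rho}$ in the antisymmetric polynomial $g(x^2)\Delta(x)$. By \eqref{e kappa}, this is up to sign the coefficient of $\prod_{i\le r}x_i^{2(\lambda_i+r-i)+1}x_{r+i}^{2(\mu_i+r-i)}$. Only the terms of $\Delta(x)$ with odd exponents on $x'$ and even exponents on $x''$ contribute. Their sum is
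\[
\pm x_1\cdots x_r\,\Delta(x_1^2,\dots,x_r^2)\,\Delta(x_{r+1}^2,\dots,x_{2r}^2),
\]
and the lemma follows.
\end{proof}

\section{Pairs of flags}\label{s flags}

Let $V=\CC^{2r}$ and $G=GL(V)$. Let $B\subset G$ be the upper triangular subgroup, $U^-$ the lower unitriangular subgroup, and $X=G/B$ the variety of complete flags $F$ in $V$. Fix $0\le p\le r$ and a partition $\nu$ with at most $2r$ parts. Let $V_\nu$ be the irreducible $G$-module of highest weight $\nu$, and let $\cL$ be the line bundle on $X$ with $H^0(X,\cL)=V_\nu^*$. The involution $\tau(F,F')=(F',F)$ of $X\times X$ lifts to $\cL\boxtimes\cL$ by exchanging the tensor factors.

Define
\[
Z_1=\{(F,F')\mid F'_p\subset F_{p+r}\},\qquad Z_2=\tau Z_1,\qquad Z=Z_1\cap Z_2 .
\]
The variety $Z_1$ is smooth of codimension $p(r-p)$, and it is the zero scheme of the tautological section of $\Hom(F'_p,V/F_{p+r})$. We give $Z$ its scheme structure as the zero scheme of the tautological section of
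\[
\mathcal N=\Hom(F'_p,V/F_{p+r})\oplus\Hom(F_p,V/F'_{p+r}).
\]

\begin{lemma}\label{l ci}
The scheme $Z$ is reduced and irreducible, of codimension $2p(r-p)=\operatorname{rank}\mathcal N$.
\end{lemma}

\begin{proof}
Stratify $Z$ by $a=\dim(F_p\cap F'_p)$. The pairs $(F_p,F_p')$ with a given value of $a$ have codimension $a(2r-2p+a)$ in $\Gr(p,V)^2$. For such a pair, requiring $F_{p+r}$ to contain $F_p'$ is a condition of codimension $(p-a)(r-p)$, and so is requiring $F'_{p+r}$ to contain $F_p$. The stratum therefore has codimension
\[
a(2r-2p+a)+2(p-a)(r-p)=2p(r-p)+a^2 .
\]
Every component of $Z$ has codimension at most $\operatorname{rank}\mathcal N$, so the stratum $a=0$ is dense and $Z$ is a local complete intersection. On that stratum the scheme $Z$ is an iterated Grassmann bundle over an open subset of $\Gr(p,V)^2$, so it is smooth and irreducible there. A generically reduced local complete intersection is reduced.
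\end{proof}

Thus $Z$ is the closure of a $G$-orbit in $X\times X$. For any such variety, $H^i(Z,\cL\boxtimes\cL)=0$ for $i>0$, and the restriction map
\begin{equation}\label{e restriction}
V_\nu^*\otimes V_\nu^*\longrightarrow\Gamma:=H^0(Z,\cL\boxtimes\cL)
\end{equation}
is surjective (\cite{Kum}; see also \cite[\S3.1]{BK}). Let $\Gamma_\kappa\subset\Gamma$ be the space of $U^-$-invariant vectors of weight $-\kappa$, so that $\Gamma\cong\bigoplus_\kappa V_\kappa^*\otimes\Gamma_\kappa$. Since $\tau$ preserves $Z$ and commutes with $G$, it acts on each $\Gamma_\kappa$.

\begin{proposition}\label{p trace}
We have $\displaystyle\sum_\kappa\tr(\tau\mid\Gamma_\kappa)\,s_\kappa(x)=D_p(\nu)(x^2)$.
\end{proposition}

\begin{proof}
Regard $x$ as a general diagonal matrix and put $g=x\tau$. The left side is the trace of $g$ on $\Gamma^*$. By Lemma~\ref{l ci}, the Koszul complex $\bigwedge^\bullet\mathcal N^*$ is a $g$-equivariant resolution of $\mathcal O_Z$. The higher cohomology of $\cL\boxtimes\cL$ on $Z$ vanishes, so the Atiyah-Bott fixed point formula \cite{AB} on $X\times X$ gives
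\[
\tr(g\mid\Gamma^*)=\sum_{g\xi=\xi}\tr\big(g\mid(\cL\boxtimes\cL)^*_\xi\big)\,
\frac{\det(1-g\mid\mathcal N_\xi)}{\det(1-g\mid T_\xi(X\times X))}.
\]
If $(F,F')$ is fixed, then $x^2F=F$. So $F$ is a coordinate flag and $F'=F$, and the fixed points are indexed by $S_{2r}$.

At a fixed point, both $\mathcal N_\xi$ and the tangent space have the form $W\oplus W$, with $g(u,v)=(xv,xu)$. On such a space $\det(1-g)=\det(1-x^2\mid W)$. At the standard flag, $W$ has the weights $x_j/x_i$ with $(i,j)\in\Psi_p$ in the first case, and with $i<j$ in the second. The trace on the line is $x^{2\nu}$. Hence the sum is \eqref{e D} evaluated at $x^2$.
\end{proof}

\section{Canonical bases and the proof of Theorem \ref{t main}}\label{s canonical}

\subsection{Background}

Let $\cU$ be the enveloping algebra of $\operatorname{Lie}U^-$, with Chevalley generators $f_1,\dots,f_{2r-1}$. Let $*$ be the anti-automorphism of $\cU$ fixing each $f_i$, and let $\bB$ be the canonical basis of $\cU$, specialized to the classical case. Put $a_i=\nu_i-\nu_{i+1}$, and let $v_\nu\in V_\nu$ be a highest weight vector. We use the following results.

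\begin{enumerate}
\item[(B1)] The involution $*$ permutes $\bB$. The space $f_i^a\cU$ is spanned by the $b\in\bB$ with $\varepsilon_i(b)\ge a$, and so $\cU f_i^a$ is spanned by those with $\varepsilon_i(b^*)\ge a$ \cite{Lus,Kas1,Kas2}.

\item[(B2)] The vectors $bv_\nu$ with $\varepsilon_i(b^*)\le a_i$ for all $i$ form a basis of $V_\nu$. They are indexed by the crystal of semistandard tableaux $S$ of shape $\nu$ with entries at most $2r$, compatibly with weights and with the $\varepsilon_i$ \cite{Kas1,KN}. We write $S(b)$ for the tableau of $b$.

\item[(B3)] For a reduced word $w=s_{i_1}\cdots s_{i_l}$, the span of the monomials $f_{i_1}^{c_1}\cdots f_{i_l}^{c_l}$ is spanned by a subset $\bB_w\subset\bB$. For $b$ as in (B2), $b\in\bB_w$ if and only if $S(b)$ lies in the Demazure crystal of $w$ \cite{Kas2}. This holds exactly when the right key of $S(b)$ is the key of weight $y\nu$ for some $y\le w$ \cite{LS}.
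\end{enumerate}

Let $\beta=2\nu-\kappa$, and set
\[
\bB(\nu,\kappa)=\{b\in\bB\text{ of weight }-\beta\mid\varepsilon_i(b)\le a_i\text{ and }\varepsilon_i(b^*)\le a_i\text{ for all }i\}.
\]
For $b$ in this set, let $T(b)$ be the filling of $\kappa/\nu$ with weakly increasing rows in which the number of $i$'s in row $j$ is the number of $j$'s in row $i$ of $S(b)$. By the crystal form of the Littlewood-Richardson rule, $b\mapsto T(b)$ is a bijection from $\bB(\nu,\kappa)$ to the LR tableaux of shape $\kappa/\nu$ and content $\nu$.

\begin{enumerate}
\item[(B4)] For $b\in\bB(\nu,\kappa)$, we have $T(b^*)=T(b)^\dagger$. Indeed, $*$ computes the crystal commutor on highest weight elements \cite{KT}, and in type $A$ the commutor is tableau switching \cite{HK,DK}.
\end{enumerate}

\subsection{A permutation basis for $\Gamma_\kappa$}

Let $w$ be the longest permutation in $S_{2r}$ which maps $\{1,\dots,p\}$ into $\{1,\dots,p+r\}$. The permutations with this property are exactly those $\le w$. The Schubert variety $X_w=\overline{BwB/B}$ consists of the flags $F'$ such that $(B/B,F')\in Z_1$.

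\begin{proposition}\label{p fixed}
We have $|\tr(\tau\mid\Gamma_\kappa)|=|\{b\in\bB(\nu,\kappa)\cap\bB_w\mid b^*=b\}|$.
\end{proposition}

\begin{proof}
The coordinate ring $\CC[U^-]$ is the graded dual of $\cU$. Let $\{b^\vee\}$ be its basis dual to $\bB$. Inversion $u\mapsto u^{-1}$ is dual to the antipode, which acts on the weight space of weight $-\beta$ as $(-1)^{\operatorname{ht}\beta}\,*$.

\textbf{Step 1: sections on $X\times X$.}
Restriction to the open cell $U^-\subset X$ embeds $V_\nu^*$ in $\CC[U^-]$. Since $V_\nu=\cU/\sum_i\cU f_i^{a_i+1}$, the image consists of the $\phi$ such that $\phi(u\exp(cf_i))$ has degree at most $a_i$ in $c$, for all $u$ and $i$. So $V_\nu^*\otimes V_\nu^*$ is the space of polynomials $\Phi(u_1,u_2)$ with this property in each argument.

Such a $\Phi$ is $U^-$-invariant if and only if $\Phi(u_1,u_2)=\phi(u_1^{-1}u_2)$ for some $\phi\in\CC[U^-]$. The degree bounds then say that $\phi$ annihilates $f_i^{a_i+1}\cU$ and $\cU f_i^{a_i+1}$ for all $i$. Moreover, $\Phi$ has weight $-\kappa$ exactly when $\phi$ is dual to the weight space of weight $-\beta$. By (B1), the $U^-$-invariants of weight $-\kappa$ in $V_\nu^*\otimes V_\nu^*$ have the basis $\{b^\vee\mid b\in\bB(\nu,\kappa)\}$. The involution $\tau$ replaces $\phi(u)$ by $\phi(u^{-1})$, so
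\begin{equation}\label{e tau}
\tau\,b^\vee=(-1)^{\operatorname{ht}\beta}(b^*)^\vee .
\end{equation}

\textbf{Step 2: restriction to $Z$.}
A point $(u_1,u_2)$ lies in $Z_1$ if and only if $u_1^{-1}u_2\in U^-\cap X_w$. The products $\exp(c_1f_{i_1})\cdots\exp(c_lf_{i_l})$ along a reduced word for $w$ are dense in $U^-\cap X_w$. By (B3), the ideal $I_1\subset\CC[U^-]$ of this variety is therefore spanned by the $b^\vee$ with $b\notin\bB_w$. The corresponding ideal $I_2$ for $Z_2$ is the image of $I_1$ under inversion, so it is spanned by the $b^\vee$ with $b^*\notin\bB_w$.

By Lemma~\ref{l ci}, the scheme $Z=Z_1\cap Z_2$ is reduced and irreducible. It contains the diagonal, so it meets $U^-\times U^-$. Hence $\Phi$ vanishes on $Z$ if and only if $\phi\in I_1+I_2$.

\textbf{Step 3: the trace.}
The surjection \eqref{e restriction} of $G$-modules remains surjective on $U^-$-invariants of each weight. By Steps 1 and 2, $\Gamma_\kappa$ has as a basis the images of the $b^\vee$ with
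\[
b\in\bB(\nu,\kappa),\qquad b\in\bB_w,\qquad b^*\in\bB_w .
\]
By \eqref{e tau}, $\tau$ permutes this basis up to the sign $(-1)^{\operatorname{ht}\beta}$, which does not depend on $b$. Its trace is that sign times the number of basis elements with $b^*=b$. For such elements the two conditions involving $\bB_w$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t main}]
Put $\kappa=\kappa(\lambda,\mu)$. If $\nu$ has more than $2r$ parts, then $\nu\not\subset\kappa$, and both sides are zero by Proposition~\ref{p lowering}. So assume $\ell(\nu)\le2r$. If $p>r$, replace $p$ by $r$. Condition (ii) is vacuous both before and after this change, since $\kappa$ has at most $2r$ rows. We now have $\nu=(m^p,\gamma)$ with $0\le p\le r$ and $\gamma\in\Par^m_r$, and $\gamma_1<m$ if $p<r$.

Apply in turn Proposition~\ref{p lowering}, Lemma~\ref{l littlewood}, Proposition~\ref{p trace}, and Proposition~\ref{p fixed}. Since $N_{\lambda\mu}^\nu\ge0$, we obtain
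\[
N_{\lambda\mu}^\nu=|\tr(\tau\mid\Gamma_\kappa)|=|\{b\in\bB(\nu,\kappa)\cap\bB_w\mid b^*=b\}| .
\]
By (B4), $b^*=b$ if and only if $T(b)$ is self-switching. It remains to show that $b\in\bB_w$ if and only if $T(b)$ satisfies (ii).

If $p=0$ or $p=r$, then $w$ is the longest element of $S_{2r}$ and both conditions are vacuous. Otherwise $\nu_1=\dots=\nu_p>\nu_{p+1}$, so the last column of $\nu$ has height $p$. The last column of the key of weight $y\nu$ is then $\{y(1),\dots,y(p)\}$, and a tableau has the same last column as its right key. By (B3) and the definition of $w$, we have $b\in\bB_w$ if and only if the last column of $S(b)$ has entries at most $p+r$. Equivalently, the first $p$ rows of $S(b)$ have entries at most $p+r$. By the definition of $T(b)$, this is condition (ii).
\end{proof}

\end{document}
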